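\documentclass{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{$C^0$-rigidity of iterated Poisson brackets of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that, on every symplectic manifold and for every $N$, the total oscillation of the $N$-fold Poisson brackets of finitely many compactly supported functions is lower semicontinuous in the uniform norm. This was known for $N=1$ and $N=2$, and it answers a question of Entov and Polterovich for $N\ge3$. More precisely, a perturbation of size $\eps$ lowers the total oscillation by at most a constant times $\eps^{2/(3N)}$. For three functions in high dimension this exponent is optimal for every $N$. We also show that the exponent $1/3$ obtained by Entov and Polterovich for the double brackets of two functions cannot be improved in general.
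\end{abstract}

{\small\noindent\emph{2020 Mathematics Subject Classification:} 53D05 (primary), 53D35, 26D10 (secondary)\\
\emph{Key words and phrases:} iterated Poisson brackets, $C^0$-rigidity, Hofer metric, product approximants}

\section{Introduction}

Let $F=(F_1,\dots,F_m)$ be a tuple of compactly supported smooth functions on a symplectic manifold $M$. Our subject is the behaviour of the iterated Poisson brackets
\begin{align}
F_I:=\{\dots\{\{F_{i_1},F_{i_2}\},F_{i_3}\},\dots,F_{i_l}\}\qquad (I=(i_1,\dots,i_l),\ |I|:=l)
\end{align}
under perturbations of $F$ that are small only in the uniform norm. We measure the size of the $N$-fold brackets by
\begin{align}\label{eq:Q}
Q_N(F):=\sum_{|I|=N+1}\osc F_I,\qquad \osc:=\max-\min .
\end{align}
Although it involves derivatives, $Q_1$ is lower semicontinuous in the uniform norm. This was proved by Entov and Polterovich~\cite{EP1} and by Buhovsky~\cite{Bu}, following work of Cardin and Viterbo~\cite{CV} and Zapolsky~\cite{Za}. The book~\cite{PR} gives an account of the field. Entov and Polterovich~\cite{EP2} proved lower semicontinuity of $Q_2$ for pairs of functions and asked whether it holds for higher brackets. As far as we know, this has remained open for every $N\ge3$.

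We answer the question affirmatively. For all $M$, $m$, $N$ and $F$ there is a constant $C$ such that
\begin{align}\label{eq:main}
Q_N(G)\ge Q_N(F)-C\,\eps^{2/(3N)}\qquad\text{whenever }\norm{G-F}\le\eps\le1 .
\end{align}
For $N=1$ this is the $2/3$-law of Buhovsky~\cite{Bu}, who also showed that it is sharp. For $N=2$ it is the rate $\eps^{1/3}$ of~\cite{EP2}, whose sharpness was left open there. We prove that the exponent in~\eqref{eq:main} is optimal for every $N\ge2$, using three functions on any manifold of sufficiently large dimension. For $N=2$, two functions and dimension at least $12$ suffice.

The starting point of the proof is an idea that Schmid~\cite{Sch} used for non-autonomous evolution equations. A generator can be moved through a product of exponentials one factor at a time, and the errors are iterated commutators. If the commutators of some fixed order are scalar, the process stops, and no further regularity is needed. In our setting the exponentials are Hamiltonian flows, and the $N$-fold brackets are bounded rather than scalar. We may assume such a bound because~\eqref{eq:main} is trivial when $Q_N(G)\ge Q_N(F)$. Flows act isometrically in the uniform norm, so the process can again be stopped at order $N$; see~\eqref{eq:through}. Entov, Polterovich and Rosen~\cite{EPR} used an estimate of this kind for symplectic integrators of $F_1+F_2$, and commutators of flows are central to~\cite{CV,EP1,EP2,Hu}.

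Applied directly to an $N$-fold bracket, this expansion has a remainder as large as its main term, which is of no use for semicontinuity. We therefore apply it only to brackets of lower order, on the short time scale $\eps^{1/N}$. It shows that the flows of these brackets are stable in Hofer's metric. The last bracket is then treated on a longer time scale by a displacement argument modelled on~\cite{Bu}. Buhovsky's argument requires uniform closeness of one of the two functions in the bracket. We remove this requirement by passing to $M\times\R^2$, where a flow records the values of its Hamiltonian in an extra coordinate, as in the standard suspension construction~\cite{Po}.

Section~2 contains the general estimates: lower order brackets are treated in Section~2.1, top order brackets in Section~2.2, and the optimality of the exponent in Section~2.3. Section~2.4 comments on the hypotheses and on what remains open. In Section~3 we deduce~\eqref{eq:main} and its sharpness, and we identify uniform limits of lower order brackets.

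\section{General rigidity results}

Manifolds are connected and without boundary, but need not be compact. We write $\norm{\,\cdot\,}$ for the uniform norm and set
\begin{align*}
\norm{F}:=\max_i\norm{F_i},\qquad |F|_N:=\max_{|I|=N+1}\norm{F_I}\qquad (F\in C_c^\infty(M)^m).
\end{align*}
A bracket of compactly supported functions has integral zero. So it either vanishes identically or takes both signs, and therefore $|F|_N\le Q_N(F)$.

A \emph{Lie polynomial} $P$ is an element of the free real Lie algebra on $X_1,\dots,X_m$, and $P(F)$ is its value under $X_i\mapsto F_i$. The nested brackets $X_I$ with $|I|=k$ span the homogeneous Lie polynomials of degree $k$.

The flow $\phi_H^t$ of $H$ satisfies $\frac{d}{dt}K\circ\phi^t_H=\{K,H\}\circ\phi_H^t$, and a canonical pair $(q,p)$ satisfies $\{q,p\}=1$. If the paths $\phi_t,\psi_t$ start at the identity and are generated by $H_t,K_t$, then $\phi_t\psi_t$ is generated by $H_t+K_t\circ\phi_t^{-1}$.

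The Hofer distance $d(\phi,\psi)$ is the infimum of $\int_0^1\osc H_t\,dt$ over all compactly supported Hamiltonians generating $\phi^{-1}\psi$. It is bi-invariant, and
\begin{align}\label{eq:hofer}
d(\phi\phi',\psi\psi')\le d(\phi,\psi)+d(\phi',\psi'),\qquad
d(\phi_T,\psi_T)\le2\int_0^T\norm{H_t-K_t}dt
\end{align}
for paths as above; see~\cite{Po}.

The only deep result we use is the energy--capacity inequality of Lalonde and McDuff (Theorem~1.1 of~\cite{LM}). It holds on every symplectic manifold and says that
\begin{align}\label{eq:LM}
\phi(W)\cap\psi(W)=\emptyset\quad\Longrightarrow\quad d(\phi,\psi)\ge\tfrac12\,c(W)
\end{align}
for compact sets $W$. Here $c(W)$ is the supremum of $\pi r^2$ over the radii $r$ of standard balls that embed symplectically in $W$. If $W$ is the product of a closed Darboux ball of radius $r$ and a rectangle of area $a$, then $c(W)\ge\min\{\pi r^2,a\}$.

\subsection{Brackets of lower order}

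We first approximate the flow of a bracket by products of the flows of the $F_i$. The point is that the error involves nothing but $|F|_N$.

\begin{prop}\label{prop:word}
Suppose $P$ is a homogeneous Lie polynomial of degree $k\le N$. Then there are indices $i_1,\dots,i_J$ and real numbers $a_1,\dots,a_J,C$, depending only on $P$ and $N$, such that the products
\begin{align*}
U_F(\tau):=\phi_{F_{i_1}}^{a_1\tau}\circ\dots\circ\phi_{F_{i_J}}^{a_J\tau}
\end{align*}
satisfy
\begin{align}\label{eq:word}
d\big(U_F(\tau),\phi^{\tau^k}_{P(F)}\big)\le C\,|F|_N\,\tau^{N+1}
\end{align}
for every symplectic manifold $M$, every $F\in C_c^\infty(M)^m$ and every $\tau\ge0$.
\end{prop}

\begin{proof}
(i) We choose the product. In the free associative algebra on $X_1,\dots,X_m$, modulo terms of degree greater than $N$, one can write
\begin{align}\label{eq:formal}
e^{a_1X_{i_1}}\dotsb e^{a_JX_{i_J}}=e^P .
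\end{align}
Indeed, by the Baker--Campbell--Hausdorff formula every such product is the exponential of a Lie polynomial. For any $I$ and $a\in\R$, a suitable iterated group commutator has the form $\exp(aX_I+\text{terms of higher degree})$. Multiplying by such commutators, we match $e^P$ successively in the degrees $1,\dots,N$.

Replace each $X_i$ by $\tau X_i$ in~\eqref{eq:formal}, differentiate in $\tau$, and multiply on the right by $e^{-\tau^kP}$. This gives
\begin{align}\label{eq:logder}
\sum_{j=1}^Ja_j\,e^{a_1\tau\ad X_{i_1}}\dotsb e^{a_{j-1}\tau\ad X_{i_{j-1}}}X_{i_j}=k\tau^{k-1}P .
\end{align}
After the terms of degree greater than $N$ are discarded, this is an identity in the free Lie algebra, so we may substitute $F$ in it.

(ii) We move the generators through the product. Put $T_i(t)H:=H\circ\phi_{F_i}^{-t}$. This operator is an isometry in the uniform norm, and $\frac d{dt}T_i(t)H=T_i(t)(\ad F_i)H$, where $(\ad F_i)H:=\{F_i,H\}$. The path $\tau\mapsto U_F(\tau)$ is generated by
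\begin{align*}
H_\tau=\sum_{j=1}^Ja_j\,T_{i_1}(a_1\tau)\dotsb T_{i_{j-1}}(a_{j-1}\tau)F_{i_j}.
\end{align*}
Up to sign, $(\ad F_i)^nF_I$ is a nested bracket of length $|I|+n$. For $|I|=l\le N$, Taylor's formula therefore gives
\begin{align}\label{eq:through}
\Big\|T_i(t)F_I-\sum_{n=0}^{N-l}\frac{t^n}{n!}(\ad F_i)^nF_I\Big\|\le|F|_N\,|t|^{N+1-l}.
\end{align}

In each summand of $H_\tau$ we apply~\eqref{eq:through} to one factor after another, starting with the innermost. At every stage a bracket of length $l$ carries the factor $\tau^{l-1}$. Each remainder is thus bounded by a constant times $|F|_N\tau^N$. We do not expand the remainders further, since the remaining factors preserve their norms. The other terms add up to the truncated left side of~\eqref{eq:logder}, evaluated at $F$. Hence
\begin{align*}
\norm{H_\tau-k\tau^{k-1}P(F)}\le C\,|F|_N\,\tau^N .
\end{align*}
Since $k\tau^{k-1}P(F)$ generates the path $\tau\mapsto\phi_{P(F)}^{\tau^k}$, the claim follows from~\eqref{eq:hofer}.
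\end{proof}

This yields an interpolation inequality of Landau--Kolmogorov type in Hofer's metric.

\begin{thm}\label{thm:lower}
Suppose $P$ is a homogeneous Lie polynomial of degree $k\le N$. Suppose further that $F,G\in C_c^\infty(M)^m$ satisfy $|F|_N,|G|_N\le L$ and $\norm{F-G}\le\delta^N$, where $0<\delta\le1$. Then
\begin{align}\label{eq:lower}
d\big(\phi^t_{P(F)},\phi^t_{P(G)}\big)\le C(1+L)\,t\,\delta^{N+1-k}\qquad(t\ge\delta),
\end{align}
where $C$ depends only on $P$ and $N$. The same estimate holds for the flows of $\alpha P(F)$ and $\alpha P(G)$ on $M\times\R^2$, uniformly in all $\alpha\in C_c^\infty(\R^2)$ with $\norm\alpha\le1$.
\end{thm}

\begin{proof}
Let $n:=\lceil t/\delta^k\rceil$ and $\tau:=(t/n)^{1/k}$, so that $n\le2t/\delta^k$ and $\tau\le\delta$. By~\eqref{eq:hofer} we have $d(U_F(\tau),U_G(\tau))\le C\delta^N\tau$. Together with~\eqref{eq:word} this gives
\begin{align*}
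d\big(\phi^{\tau^k}_{P(F)},\phi^{\tau^k}_{P(G)}\big)\le C(1+L)\delta^{N+1}.
\end{align*}
Passing to $n$-th powers multiplies the distance by at most $n$, which proves~\eqref{eq:lower}.

For the last assertion, choose $\alpha_0\in C_c^\infty(\R^2,[0,1])$ equal to $1$ near the support of $\alpha$. Consider the $2m$-tuples $\hat F:=(\alpha F,\alpha_0F)$ and $\hat G:=(\alpha G,\alpha_0G)$. Since $\{\alpha,\alpha_0\}=0$, their brackets are those of $F$ and $G$ multiplied by powers of $\alpha$ and $\alpha_0$. So they satisfy the hypotheses with the same $L$ and $\delta$.

Write $P$ as a combination of nested brackets. In each of them take the first entry from the first half of the tuple and all other entries from the second half. This defines a homogeneous Lie polynomial $\hat P$ of degree $k$, independent of $\alpha$, with $\hat P(\hat F)=\alpha P(F)$ and $\hat P(\hat G)=\alpha P(G)$. Now apply~\eqref{eq:lower} to $\hat P$.
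\end{proof}

\subsection{Brackets of top order}

Every Lie monomial containing $N$ brackets is the bracket of two monomials of degree at most $N$. The next theorem therefore applies to all of them.

\begin{thm}\label{thm:top}
Suppose $A$ and $B$ are homogeneous Lie polynomials of degrees at most $N$, and let $F\in C_c^\infty(M)^m$ and $L\ge0$. Then there is a constant $C$ such that
\begin{align*}
\max\,\{A(G),B(G)\}\ \ge\ \max\,\{A(F),B(F)\}-C\eps^{2/(3N)}
\end{align*}
for all $\eps\in(0,1]$ and all $G\in C_c^\infty(M)^m$ with $\norm{G-F}\le\eps$ and $|G|_N\le L$. Here the braces denote the Poisson bracket and the maxima are taken over $M$.
\end{thm}

\begin{proof}
We may assume $L\ge|F|_N$. Constants may depend on $M,N,A,B,F,L$, but not on $G$ or $\eps$. Put $K_F:=\{A(F),B(F)\}$, define $K_G$ likewise, and let
\begin{align*}
\mu:=\max K_F,\qquad\Delta:=\mu-\max K_G,\qquad\delta:=\eps^{1/N}.
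\end{align*}
We may assume $\Delta>0$, and we have to show $\Delta\le C\delta^{2/3}$. Note that $\Delta\le\mu$, because $\max K_G\ge0$.

(i) We fix a time scale. Take a Darboux chart centred at a maximum point of $K_F$. In this chart $K_F(x)\ge\mu-C|x|^2$ near the origin, and the Hamiltonian vector fields of $A(F)$ and $B(F)$ are bounded there. So, for a sufficiently small constant $c>0$ and
\begin{align*}
t:=c\sqrt\Delta,
\end{align*}
the closed ball $\mathcal B$ of radius $t$ lies in the chart and
\begin{align}\label{eq:nearmax}
K_F\big(\phi^{s'}_{B(F)}\phi^s_{A(F)}x\big)\ge\mu-\Delta/2\qquad(x\in\mathcal B,\ |s|,|s'|\le t).
\end{align}
If $t<\delta$, then $\Delta\le C\delta^2$ and we are done. Assume from now on that $t\ge\delta$.

(ii) We displace a set in $M\times\R^2$. Let $(u,v)$ be a canonical pair on $\R^2$. Choose $\alpha,\beta\in C_c^\infty(\R^2)$ of norm at most $1$ with $\alpha=u$ and $\beta=1$ near the rectangle $[-\frac12,\frac12]\times[-R,R]$. For $a,b\in C_c^\infty(M)$, and as long as the trajectories stay over this rectangle,
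\begin{align}\label{eq:lift}
\phi^s_{\alpha a}(x,u,v)=\big(\phi_a^{us}x,\,u,\,v-s\,a(x)\big),\qquad
\phi^s_{\beta b}(x,u,v)=\big(\phi_b^sx,\,u,\,v\big).
\end{align}
We take $R$ so large that this covers all trajectories below. It does not matter that $R$ depends on $G$, since Theorem~\ref{thm:lower} is uniform in the cutoff. Set
\begin{align*}
\Gamma_F:=\phi^{-t}_{\alpha A(F)}\,\phi^t_{\beta B(F)}\,\phi^t_{\alpha A(F)},\qquad
W:=\mathcal B\times[-\tfrac12,\tfrac12]\times[0,t^2\Delta/4],
\end{align*}
and define $\Gamma_G$ likewise.

Let $(x,u,v)\in W$ and $y:=\phi^{ut}_{A(F)}x$. Since $A(F)(y)=A(F)(x)$, the last coordinate of $\Gamma_F(x,u,v)$ is
\begin{align*}
v-tA(F)(y)+tA(F)(\phi^t_{B(F)}y)=v+t\int_0^tK_F(\phi^s_{B(F)}y)\,ds .
\end{align*}
By~\eqref{eq:nearmax} this is at least $t^2(\mu-\Delta/2)$. The same formula for $G$, together with the global bound $K_G\le\mu-\Delta$, shows that the last coordinate is at most $t^2(\mu-3\Delta/4)$ on $\Gamma_G(W)$. Thus $\Gamma_F(W)$ and $\Gamma_G(W)$ are disjoint.

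(iii) We compare two bounds for $d(\Gamma_F,\Gamma_G)$. By~\eqref{eq:LM} on the one hand, and by~\eqref{eq:hofer} and Theorem~\ref{thm:lower} on the other,
\begin{align*}
\tfrac12\min\{\pi t^2,\ t^2\Delta/4\}\le d(\Gamma_F,\Gamma_G)\le Ct\delta .
\end{align*}
As $\Delta\le\mu$, it follows that $t\Delta\le C\delta$. This means $\Delta^{3/2}\le C\delta$, which is the required bound.
\end{proof}

\subsection{Optimality of the exponent}

We now construct perturbations that attain the rate in Theorem~\ref{thm:top}. They rest on the mechanism of an example of Polterovich, recorded in~\cite{Hu}: the bracket of two rapid oscillations with different phases can have a non-oscillating part. The difficulty is to keep all $N$-fold brackets bounded. For this we cut space into thin slabs and use on each slab a phase that almost commutes with the unperturbed functions. Neighbouring slabs use different degrees of freedom, so their phases commute with each other.

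Let $I_0:=(1,2,\dots,2,3)$, where the entry $2$ occurs $N-1$ times.

\begin{thm}\label{thm:sharp}
Suppose $N\ge2$ and $2d\ge4N+4$. Then there are $F\in C_c^\infty(\R^{2d})^3$, with $F_3=F_1$ and $F_{I_0}(0)=\max F_{I_0}>0$, and constants $C,\kappa_0,\eps_0>0$ with the following property. For all $\kappa\in(0,\kappa_0]$ and $\eps\in(0,\eps_0]$ there is $G\in C_c^\infty(\R^{2d})^3$ such that
\begin{itemize}
\item[(a)] $\norm{G-F}\le\eps$, and $G=F$ outside the ball $|x|\le\eps^{1/(3N)}$;
\item[(b)] $\norm{G_I-F_I}\le C\kappa$ whenever $|I|=N+1$;
\item[(c)] $\max G_{I_0}\le\max F_{I_0}-\kappa^2\eps^{2/(3N)}$.
\end{itemize}
If $N$ is even, one can also achieve $G_3=G_1$.
\end{thm}

\begin{proof}
Among the coordinates of $x\in\R^{2d}$ we single out the $2N+2$ canonical pairs
\begin{align*}
(q,p),\quad(r,\rho),\quad(y_\nu,z_\nu),\quad(\xi_{\nu k},\eta_{\nu k})\qquad(\nu\in\{0,1\},\ 0\le k\le N-2).
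\end{align*}
We write $D:=\partial_r^{N-1}$. We fix smooth functions $\chi$ on $\R^{2d}$ and $\theta$ on $\R$, with values in $[0,1]$, which are supported in the open unit ball and equal $1$ near the closed ball of radius $1/2$.

\smallskip
(i) \emph{The unperturbed functions.} Let
\begin{align*}
g:=\sum_{\nu,k}\xi_{\nu k}\,r^k-r^{N-1}|x|^2 .
\end{align*}
Then $D(qg)$ is a cubic form, and
\begin{align*}
\partial_qD(qg)=-(N-1)!\,\big(|x|^2-r^2+2q^2\big)-\tfrac12(N+1)!\,r^2\le-|x|^2 .
\end{align*}

For each $n\ge1$ there is $\vartheta_n\in C_c^\infty(\R)$ with $\vartheta_n(s)=s^n/n!$ near $0$ and $|\vartheta_n^{(n)}|\le1$. To obtain it, integrate $\theta$ from $0$ a total of $n$ times. The result is a polynomial of degree less than $n$ on each of the half-lines $|s|\ge1$, and we cut it off on a sufficiently large scale.

Let $f_0$ be the product of $\vartheta_1(q)\vartheta_{N-1}(r)$ with $\theta$ evaluated at each of the other coordinates. Then $\partial_qDf_0\le1$. Choose $R_0$ such that $\chi(x/R_0)=1$ on a ball containing the support of $f_0$, and put $f:=f_0+\gamma'\chi(x/R_0)\,qg$. For small $\gamma'>0$ we have
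\begin{align*}
\partial_qDf(0)=1,\qquad\partial_qDf\le1-c_0\min\{|x|^2,1\}
\end{align*}
with some $c_0>0$. Near the origin $Df-q$ is a cubic form, $f=O(|x|^2)$ and $\partial_pf=O(|x|^3)$. Hence $\{Df,f\}=O(|x|^3)$. Now define
\begin{align*}
F_1=F_3:=p\,\chi(x/R)+\gamma f,\qquad F_2:=\rho\,\chi(x/R),
\end{align*}
with $R$ so large that $f$ is supported in $|x|<R/2$. On that ball
\begin{align*}
F_{I_0}=\{DF_1,F_1\}=\gamma\,\partial_qDf+\gamma^2\{Df,f\},
\end{align*}
and outside it $F_{I_0}=O(R^{1-N})$ by scaling. Choosing first $\gamma>0$ small and then $R$ large, we obtain
\begin{align}\label{eq:peak}
F_{I_0}(0)=\gamma,\qquad F_{I_0}\le\gamma-c_1\min\{|x|^2,1\}
\end{align}
with some $c_1>0$. All further computations take place near the origin, where
\begin{align}\label{eq:model}
F_1=p+\gamma q\Big(\frac{r^{N-1}}{(N-1)!}+\gamma'g\Big),\qquad F_2=\rho .
\end{align}

\smallskip
(ii) \emph{The perturbation.} Define the scales $\ell$ and $\tau$ by
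\begin{align*}
\tau=\ell^3,\qquad\eps=\tau^N .
\end{align*}
For an integer $j$ with $|j\tau|\le2\ell$, let $\nu=\nu(j)\in\{0,1\}$ be its parity, and write
\begin{align*}
(r-j\tau)^{N-1}=r^{N-1}+\sum_{k=0}^{N-2}s_{jk}r^k,\qquad
Z_j:=z_\nu+2\sum_{k=0}^{N-2}s_{jk}\,(z_\nu\xi_{\nu k}-y_\nu\eta_{\nu k}).
\end{align*}
Then $s_{jk}=O(\ell)$, and $Z_j$ Poisson commutes with $q,p,r,\rho$ and $Z_{j\pm1}$. Each function $z_\nu\xi_{\nu k}-y_\nu\eta_{\nu k}$ commutes with $|x|^2$, so $\{Z_j,|x|^2\}=-2y_\nu$. Also $\{Z_j,\xi_{\nu k}\}=2s_{jk}y_\nu$. By~\eqref{eq:model} it follows that
\begin{align}\label{eq:phase}
\{Z_j,F_1\}=2\gamma\gamma'\,q\,y_\nu\,(r-j\tau)^{N-1},\qquad\{Z_j,F_2\}=0 .
\end{align}

Let $\psi(s):=\theta(s)e^{i\lambda s}$ with $\lambda\in\R\setminus\{0\}$. Define the unimodular number $\sigma$ by $\bar\sigma(i\lambda)^{N-1}=-i|\lambda|^{N-1}$. If $N$ is even, we choose the sign of $\lambda$ so that $\sigma=1$. The function
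\begin{align*}
\Psi:=\Im\big(\bar\sigma\,\psi^{(N-1)}\,\overline\psi\,\big)=-|\lambda|^{N-1}\theta^2+O(|\lambda|^{N-2})
\end{align*}
is supported in $(-1,1)$. For each $s$, at most two of the numbers $\Psi(s-j)$ are non-zero, and $\theta(s-j)=1$ for some integer $j$. We can thus fix $|\lambda|$ so large that
\begin{align}\label{eq:neg}
\sum_{j\in\mathbb Z} w_j\Psi(s-j)\le-1\qquad\text{for all }s\in\R\text{ and all }w_j\in[\tfrac14,2].
\end{align}
Finally, set
\begin{align*}
\zeta:=\kappa\eps\,\chi(x/\ell)\sum_j\Big(1+\frac{y_{\nu(j)}}\ell\Big)\psi\Big(\frac r\tau-j\Big)e^{iZ_j/\eps},
\qquad h:=\Re\zeta,\quad\tilde h:=\Re(\sigma\zeta),
\end{align*}
and $G:=(F_1+h,\,F_2,\,F_3+\tilde h)$. Then (a) holds for $\kappa\le1/4$, and $G_3=G_1$ for even $N$. From now on, constants are independent of $\kappa$, $\ell$ and $j$.

\smallskip
(iii) \emph{Proof of} (b). Let $\mathcal S$ be the class of families of smooth functions, indexed by $(\kappa,\ell)$, which are supported in $|x|\le\ell$ and on each slab $j\le r/\tau\le j+1$ meeting this ball have the form
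\begin{align}\label{eq:args}
b\Big(\frac x\ell,\ \frac r\tau-j,\ \frac{Z_j}\eps,\ \frac{Z_{j+1}}\eps\Big).
\end{align}
Here $b$ may depend on $\kappa,\ell,j$, but $b$ and each of its derivatives are bounded uniformly in these parameters, and $b$ vanishes when its first argument lies outside the unit ball. We have $h,\tilde h\in\kappa\eps\,\mathcal S$.

By~\eqref{eq:phase}, the bracket of any argument in~\eqref{eq:args} with $F_1$ or $F_2$ is $\tau^{-1}$ times a function of $(x/\ell,\,r/\tau-j)$ which is uniformly bounded, along with each derivative, on the relevant domain. The bracket of two arguments is $(\eps\ell)^{-1}$ times such a function, because $r$, $Z_j$ and $Z_{j+1}$ commute. The chain rule gives
\begin{align}\label{eq:calc}
\{\mathcal S,F_i\}\subset\tau^{-1}\mathcal S,\qquad
\eps\{\mathcal S,\mathcal S\}\subset\ell^{-1}\mathcal S\subset\tau^{-1}\mathcal S .
\end{align}
In particular $\{\mathcal S,G_i\}\subset\tau^{-1}\mathcal S$. By the Jacobi identity, $\ad F_I$ is a linear combination of products of $|I|$ operators $\ad F_i$. Hence $\{F_I,\mathcal S\}\subset\tau^{-|I|}\mathcal S$. From
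\begin{align*}
G_{(I,i)}-F_{(I,i)}=\{G_I-F_I,G_i\}+\{F_I,G_i-F_i\}
\end{align*}
we now obtain by induction that $G_I-F_I\in\kappa\,\tau^{N+1-|I|}\mathcal S$. For $|I|=N+1$ this is (b).

\smallskip
(iv) \emph{Proof of} (c). On $|x|\le\ell$ we have
\begin{align}\label{eq:three}
G_{I_0}-F_{I_0}=\{Dh,F_1\}+\{DF_1,\tilde h\}+\{Dh,\tilde h\},
\end{align}
where $Dh\in\kappa\tau\,\mathcal S$. We apply the chain rule again, with more precise bounds. Let $Z$ stand for $Z_j$ or $Z_{j+1}$. By~\eqref{eq:model} and~\eqref{eq:phase}, and because $DF_1-\gamma q$ is a cubic form, we have on the $j$-th slab
\begin{align}\label{eq:fine}
\tau\{a,F_1\}=O(|x|^2),\quad\eps\{DF_1,a\}=O(|x|^2)
\qquad\text{for }a\in\Big\{\frac{y_0}\ell,\frac{y_1}\ell,\frac r\tau,\frac Z\eps\Big\}.
\end{align}
If $a$ is any other component of $x/\ell$, both expressions are $O(\tau/\ell)=O(\ell^2)$. By~\eqref{eq:calc}, the last term in~\eqref{eq:three} is $O(\kappa^2\tau/\ell)$. Altogether,
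\begin{align}\label{eq:outer}
|G_{I_0}-F_{I_0}|\le C\kappa\ell^2 .
\end{align}

Now let $|x|\le\ell/2$. Here $\chi(x/\ell)=1$, so $Dh$ and $\tilde h$ depend only on the arguments listed in~\eqref{eq:fine}. The first two terms in~\eqref{eq:three} are therefore $O(\kappa|x|^2)$.

The last term can be computed exactly. Summands with different $j$ do not interact: either their supports are disjoint, or they depend only on $r$ and on disjoint sets of canonical pairs. For a single $j$ put $a:=1+y_\nu/\ell$ and $\varphi:=Z_j/\eps$. Both commute with $r$, and for complex functions $\omega_1,\omega_2$ of $r$ one has
\begin{align*}
\big\{a\Re(\omega_1e^{i\varphi}),\,a\Re(\omega_2e^{i\varphi})\big\}=a\,\{a,\varphi\}\,\Im(\omega_1\overline{\omega_2}).
\end{align*}
Consequently,
\begin{align*}
\{Dh,\tilde h\}=\kappa^2\ell^2\sum_j\Big(1+\frac{y_{\nu(j)}}\ell\Big)\{y_{\nu(j)},Z_j\}\,\Psi\Big(\frac r\tau-j\Big).
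\end{align*}
Since $\{y_{\nu(j)},Z_j\}=1+O(\ell^2)$, this is at most $-\kappa^2\ell^2$ for small $\ell$, by~\eqref{eq:neg}. Using~\eqref{eq:peak} and~\eqref{eq:outer}, we arrive at
\begin{align*}
G_{I_0}\le
\begin{cases}
\gamma-(c_1-C\kappa)|x|^2-\kappa^2\ell^2,&|x|\le\ell/2,\\
\gamma-(c_1/4-C\kappa)\,\ell^2,&|x|\ge\ell/2 .
\end{cases}
\end{align*}
For small $\kappa$ both bounds are at most $\gamma-\kappa^2\ell^2$. Since $\ell^2=\eps^{2/(3N)}$, this is (c).
\end{proof}

\subsection{Some remarks}

1. The bound on $|G|_N$ cannot be dropped from Theorem~\ref{thm:top}. It is shown in~\cite{EP2} that the maximum of the single bracket $\{\{F_1,F_2\},F_1\}$ is not lower semicontinuous. That paper also treats functionals which control each of the two double brackets from one side only. We do not extend these one-sided results to higher order.

\smallskip
2. For functions of one variable, a perturbation of size $\eps$ lowers the maximum of the $N$-th derivative by $O(\eps^{2/(N+2)})$. Indeed, a central difference quotient with step $t$ gives the bound $O(t^2+\eps t^{-N})$. For $N=1$ this agrees with Buhovsky's law, so one might expect the exponent $2/(N+2)$ for $N$-fold brackets. Theorem~\ref{thm:sharp} shows that the analogy fails for every $N\ge2$.

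\smallskip
3. By the last assertion of Theorem~\ref{thm:sharp}, the exponent in Theorem~\ref{thm:top} is optimal already for two functions when $N$ is even. We do not determine the best exponent on manifolds of low dimension, nor the best exponent for the sum $Q_N$ of exactly two functions when $N\ge3$. Lower semicontinuity and the bound~\eqref{eq:main} hold in these cases too.

\section{Some applications of the general results}

\subsection{The functionals of Entov and Polterovich}

For the functionals $Q_N$, the boundedness hypothesis of Theorem~\ref{thm:top} can be removed.

\begin{cor}\label{cor:lsc}
Let $M$ be a symplectic manifold and let $m,N\ge1$. For every $F\in C_c^\infty(M)^m$ there is a constant $C$ such that~\eqref{eq:main} holds for all $G\in C_c^\infty(M)^m$. In particular, $Q_N$ is lower semicontinuous in the uniform norm.
\end{cor}

\begin{proof}
If $Q_N(G)\ge Q_N(F)$, there is nothing to prove. Otherwise $|G|_N\le L:=Q_N(F)$. For each $I=(J,i)$ of length $N+1$, apply Theorem~\ref{thm:top} with $A=\pm X_J$ and $B=X_i$. This gives $\osc G_I\ge\osc F_I-C\eps^{2/(3N)}$, and we sum over $I$.
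\end{proof}

The same proof applies if the sum~\eqref{eq:Q} runs over all Lie monomials with $N$ brackets, if its terms carry positive weights, or if the oscillation is replaced by the uniform norm.

\begin{cor}\label{cor:sharp}
Suppose that either
\begin{itemize}
\item[(i)] $N=2$, $m=2$ and $\dim M\ge12$, or
\item[(ii)] $N\ge2$, $m=3$ and $\dim M$ is sufficiently large in terms of $N$.
\end{itemize}
Then there are $F\in C_c^\infty(M)^m$ and $c>0$ such that, for all small $\eps>0$,
\begin{align*}
\inf_{\norm{G-F}\le\eps}Q_N(G)\le Q_N(F)-c\,\eps^{2/(3N)} .
\end{align*}
\end{cor}

\begin{proof}
Composing with a dilation of $\R^{2d}$ preserves uniform norms and multiplies $Q_N$ by a positive constant. Compactly supported examples on $\R^{2d}$ can therefore be moved into a Darboux ball of $M$, and we may assume $M=\R^{2d}$.

Take $F$ and $G$ from Theorem~\ref{thm:sharp}, with $\kappa$ small and fixed. For small $\eps$, both $F_{I_0}$ and $G_{I_0}$ are positive on the ball where they differ. Their minima are negative and hence equal, so
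\begin{align}\label{eq:drop}
\osc G_{I_0}\le\osc F_{I_0}-\kappa^2\eps^{2/(3N)} .
\end{align}
It remains to make sure that the other brackets do not compensate for this loss.

(i) Here $F_3=F_1$ and $G_3=G_1$, and we use the pairs $(F_1,F_2)$ and $(G_1,G_2)$. Up to sign, the only other double bracket is $F_{(1,2,2)}$. By~\eqref{eq:model} it equals $-6\gamma\gamma'qr$ near the origin, so it vanishes at $0$ and takes both signs. By (a) and (b), its maximum and minimum are unchanged if $\kappa$ and $\eps$ are small. The claim follows from~\eqref{eq:drop}.

(ii) Let $I_0'$ arise from $I_0$ by exchanging the first two entries, so that $F_{I_0'}=-F_{I_0}$. Call a word $I$ of length $N+1$ \emph{ordinary} if its first two entries differ and $I\ne I_0,I_0'$. We construct $E\in C_c^\infty(\R^{2d})^3$ such that $E_{I_0}=0$, while $E_I\not\equiv0$ for every ordinary $I$.

In the free Lie algebra on $Y_1,Y_2$, let $Y_3:=Y_{(1,2,\dots,2)}$ be of degree $N$. We claim that $Y_I\ne0$ for ordinary $I$. Otherwise let $(J,i)$ be the shortest initial segment of $I$ with $Y_{(J,i)}=0$. Commuting elements of a free Lie algebra are linearly dependent, so $Y_J$ is a non-zero multiple of $Y_i$. The case $|J|=1$ is excluded because the first two entries of $I$ differ. Thus $|J|\ge2$, which forces $i=3$. Comparing degrees in $Y_1$ and $Y_2$, we see that $J$ consists of one entry $1$ and $N-1$ entries $2$. As its first two entries differ, $I$ equals $I_0$ or $I_0'$, a contradiction.

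The elements $Y_I$ have degree at most $N(N+1)$. The free nilpotent Lie algebra of that step on two generators is finite-dimensional, so it embeds in $\mathfrak{gl}(d,\R)$ for large $d$. The latter embeds in the Poisson algebra of quadratic forms on $\R^{2d}$. Let $E_1,E_2$ be the images of $Y_1,Y_2$ multiplied by a cutoff equal to $1$ near the origin, and put $E_3:=E_{(1,2,\dots,2)}$. Then $E_{I_0}=\{E_3,E_3\}=0$. For ordinary $I$, the function $E_I$ is non-zero and hence takes both signs.

Translate $E$ so that its support is disjoint from that of $F$ and from the unit ball. Multiply it by a large constant and add it to both $F$ and $G$. By (b), the extrema of all ordinary brackets are then attained on the support of $E$, so they are the same for the two tuples. The brackets indexed by $I_0$ and $I_0'$ are unaffected, and all remaining brackets vanish. The claim again follows from~\eqref{eq:drop}.
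\end{proof}

\subsection{Limits of brackets}

In Polterovich's example, two sequences of functions tend uniformly to zero while their brackets tend uniformly to a non-zero function. Humili\`ere~\cite{Hu} showed that such wrong limits do not occur for pseudo-representations of normed Lie algebras. A bound on brackets of higher order also excludes them, even locally.

\begin{cor}\label{cor:limit}
Let $P$ be a homogeneous Lie polynomial of degree $k\le N$, let $V\subset M$ be open and non-empty, and let $F\in C_c^\infty(M)^m$ and $L\ge0$. Then there is a constant $C$ such that
\begin{align*}
\inf_V|P(G)-P(F)|\le C\eps^{(N+1-k)/N}
\end{align*}
for all small $\eps$ and all $G$ with $\norm{G-F}\le\eps$ and $|G|_N\le L$. In particular, if $G^n\to F$ uniformly, $Q_N(G^n)$ is bounded and $P(G^n)$ converges uniformly on $V$, then the limit is $P(F)|_V$.
\end{cor}

\begin{proof}
Put $a:=P(F)$, $b:=P(G)$ and $\mu:=\inf_V|a-b|$, and assume $\mu>0$. Fix a closed Darboux ball $\mathcal B$ of radius $r_0$ and a time $t>0$ such that $\phi_a^s(\mathcal B)\subset V$ for $|s|\le t$. Let
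\begin{align*}
W:=\mathcal B\times[-\tfrac12,\tfrac12]\times[0,t\mu/2],
\end{align*}
and choose $\alpha$ as in~\eqref{eq:lift}.

Suppose $(y,u,v)$ lies in both $\phi^t_{\alpha a}(W)$ and $\phi^t_{\alpha b}(W)$. Then $y\in V$. Since $a$ and $b$ are constant along their own flows, both $v+ta(y)$ and $v+tb(y)$ lie in $[0,t\mu/2]$. This gives $|a(y)-b(y)|\le\mu/2$, which is impossible. So the two sets are disjoint, and~\eqref{eq:LM} and Theorem~\ref{thm:lower} yield
\begin{align*}
\min\{\pi r_0^2,\ t\mu/2\}\le Ct\,\eps^{(N+1-k)/N}
\end{align*}
for small $\eps$. Once the right side is less than $\pi r_0^2$, this is the asserted estimate.

For the last statement, apply the estimate to arbitrarily small open subsets of $V$ and use the continuity of the limit.
\end{proof}

\end{document}
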